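\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sD}{{\mathscr D}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\Orb}{{\mathbb O}}
\newcommand{\RA}{{\mathbf A}}
\newcommand{\xo}{X^\circ}
\newcommand{\wh}{\widehat}
\newcommand{\tens}{\otimes}
\newcommand{\Ltens}{\otimes^{L}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sEnd}{\mathscr{E}nd}
\newcommand{\Hom}{\operatorname{Hom}}
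\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\GK}{\operatorname{GK}}
\newcommand{\gr}{\operatorname{gr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defin}[thm]{Definition}

\title[Quantizations and noncommutative resolutions]{Smooth quantizations and noncommutative resolutions of symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a conical symplectic singularity has a noncommutative crepant resolution as soon as one of its filtered quantizations is homologically smooth. No commutative crepant resolution is assumed to exist. We also prove that for a simple quotient of the enveloping algebra of a semisimple Lie algebra, homological smoothness, finiteness of global dimension and regularity of the infinitesimal character are equivalent. Together these results give noncommutative crepant resolutions for many normalized nilpotent orbit closures that have no symplectic resolution, including those of several rigid orbits in type $E_8$.
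\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{}\label{ss:setup}
Let $Y=\Spec R$ be a conical symplectic singularity of dimension $2n>0$. Thus $R=\bigoplus_{i\geq0}R_i$ is a finitely generated normal domain with $R_0=\bC$, and $Y^{reg}$ carries a symplectic form $\omega$ of weight $d>0$ which extends to a regular $2$-form on a resolution of $Y$. A {\em quantization} of $R$ is a filtered algebra $A$ with $\gr A=R$ whose commutator lowers the filtration by $d$ and induces the Poisson bracket. We call an algebra {\em regular} if it has finite global dimension, and {\em smooth} if it is perfect as a bimodule over itself. Smooth algebras are regular.

\subsection{}
For a Kleinian singularity the quantizations are the algebras $\cO^\lambda$ of Crawley-Boevey and Holland \cite{CBH}, and the regular ones are smooth. Boyarchenko \cite{Bo}, following the work of Gordon and Stafford on Hilbert schemes \cite{GS}, showed that a regular $\cO^\lambda$ is Morita equivalent to a quantization of the minimal resolution. In this sense a regular quantization of the singularity already contains its resolution. Localization theorems of this kind are now available for all conical symplectic resolutions \cite{BPW}.

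All these results start from a given resolution, and in dimension greater than $2$ many symplectic singularities have no symplectic resolution at all. One can still ask whether a smooth quantization resolves $Y$. We show that it does, if the resolution is allowed to be noncommutative in the sense of Van den Bergh \cite{VdB1}.

\subsection{}\label{ss:results}
Our results are the following.
\begin{enumerate}[(1)]
\item If $R$ has a smooth quantization, then there is a nonzero graded reflexive $R$-module $M$ such that $\End_R(M)$ is Cohen--Macaulay and regular. That is, $Y$ has a noncommutative crepant resolution.
\item Let $\fg$ be a semisimple Lie algebra and $I\subset U(\fg)$ a maximal ideal. Then $U(\fg)/I$ is smooth if and only if it is regular, and this happens if and only if the infinitesimal character of $I$ is regular.
\end{enumerate}
Statement (1) is the main result, Theorem \ref{t:main}. It is proved in Section \ref{s:proof}, after preparations in Sections \ref{s:geom} and \ref{s:quant}. Statement (2) is Theorem \ref{t:simple}.

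The second result makes the hypothesis of the first easy to check for nilpotent orbits (Corollary \ref{c:orbits}). For instance, the normalized closure of the $200$-dimensional orbit $A_4+A_3$ in $E_8$ has a noncommutative crepant resolution. This variety is $\mathbb Q$-factorial and terminal, and it is not a quotient singularity.

\subsection{}
The closest earlier result is Kaledin's theorem \cite{Ka}, which constructs a tilting bundle, and hence a noncommutative crepant resolution, from a symplectic resolution of $Y$. We use the strategy of that paper and of \cite{BK1,BMR}: quantize in characteristic $p$, split an Azumaya algebra, and lift a rigid bundle to characteristic $0$. In our situation the Azumaya algebra lives only on the smooth locus of a terminalization, which is not proper over $Y$. Moreover, finiteness of global dimension cannot come from geometry, so it has to be transported from the given complex algebra $A$. We do this by identifying the reduction of $A$ modulo $p$ with a Frobenius-constant quantization of Bezrukavnikov and Kaledin \cite{BK2}. The Brauer classes of such quantizations are studied in \cite{BV,KT}. We need no formula for them, and deduce the splitting from a symmetry.

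Other sources of noncommutative crepant resolutions are finite quotients, reductive quotients \cite{SV} and rectangular Lefschetz decompositions \cite{Ku}; see the survey \cite{VdB2}. The last method gives categorical crepant resolutions of minimal orbit closures in the non-simply-laced types (for the decomposition in type $F_4$ see \cite{Sm}).

For {\em minimal} primitive ideals the analogue of (2) is due to Hodges and Smith \cite{HS} and to Joseph and Stafford \cite{JS}. The convolution argument in one half of our proof of (2) is close in spirit to the study of maximal IC sheaves by Lusztig and Yun \cite{LY}.

\subsection{}
We do not prove the converse of (1). In particular, (2) shows that the minimal orbit closures of types $D$ and $E$ have no regular quantization, but we do not decide whether they have noncommutative crepant resolutions. We also do not know whether ``smooth'' can be replaced by ``regular'' in (1) for every $Y$.

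\subsection{}
Gradings and $\Gm$-actions are used interchangeably, and $\theta$ denotes the Euler vector field. The symplectic form identifies polyvector fields with differential forms. For a nonnegatively graded ring $S$ we write $\wh S=\prod_i S_i$. Gelfand--Kirillov dimension is denoted by $\GK$, and $A^e=A\tens A^{op}$. A Cohen--Macaulay module or sheaf always means a maximal Cohen--Macaulay one.

\section{Geometry of the terminalization}\label{s:geom}

\subsection{}\label{ss:term}
Fix a $\mathbb Q$-factorial terminalization $X\to Y$, and let $\xo$ be the smooth locus of $X$. We use the following standard facts; see \cite[\S2]{Lo1} and the work of Namikawa cited there. The action of $\Gm$ lifts to $X$, and the morphism $X\to Y$ is projective and is an isomorphism over $Y^{reg}$. Both varieties have rational Gorenstein singularities. The form $\omega$ extends to a symplectic form on $\xo$, and $X\setminus\xo$ has codimension at least $4$.

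It follows that $H^0(X,\cO)=R$ and $H^{>0}(X,\cO)=0$. For a Cohen--Macaulay sheaf $\mathcal F$ on $X$ we have
\begin{equation}\label{e:depth}
H^i(\xo,\mathcal F)=H^i(X,\mathcal F)\qquad (i\leq 2).
\end{equation}
In particular $H^1(\xo,\cO)=H^2(\xo,\cO)=0$. By Grothendieck's finiteness theorem \cite[Exp.~VIII]{SGA2}, the groups $H^0$ and $H^1$ of any vector bundle on $\xo$ are finite $R$-modules.

\begin{lem}\label{l:forms}
There is no nonzero $\Gm$-invariant $2$-form on $\xo$.
\end{lem}
\begin{proof}
Let $Z\to Y$ be an equivariant projective resolution whose central fiber is a simple normal crossing divisor. An invariant $2$-form $\beta$ extends to $Z$ by \cite{Na1}. The open Bia\l ynicki-Birula cell of $Z$ retracts onto a smooth subvariety $Z_0$ of the central fiber. Letting the element of $\Gm$ tend to $0$, we see that on this cell $\beta$ is the pullback of $\beta|_{Z_0}$. Since $Y$ has rational singularities, $\beta$ vanishes on each component of the central fiber \cite[Lemma 1.2]{Na2}. Hence $\beta=0$.
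\end{proof}

\subsection{}\label{ss:reduction}
Choose a finitely generated subring $\Lambda\subset\bC$, smooth over $\bZ$, over which the above data are defined and flat. We allow ourselves to enlarge and localize $\Lambda$ finitely many times. After that we choose a homomorphism
\begin{equation}\label{e:point}
\Lambda\longrightarrow\bF_p
\end{equation}
to a {\em prime} field. Such homomorphisms exist for infinitely many $p$, by the Chebotarev theorem. Put $k=\overline{\bF}_p$, and let $W$ be the ring of Witt vectors of $k$.

Choose \'etale coordinates on $\Spec\Lambda$ near the point \eqref{e:point}, and lift their values to algebraically independent elements of $W$. This lifts \eqref{e:point} to an embedding $\Lambda\subset W$. By comparing transcendence degrees we can then embed $W$ in $\bC$ over $\Lambda$. Thus $R=R_W\tens_W\bC$.

After localizing $\Lambda$ we may assume that $p\nmid 6d$ and that $X_k$, $Y_k$ are normal and Cohen--Macaulay. We may also assume that the assertions of \S\ref{ss:term} about $\omega$, the map to $Y$, codimension and cohomology hold over $k$, and so does Lemma \ref{l:forms}. Finally, we may assume that $Y_k$ is Frobenius split \cite{Ha}.

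We write $X'$ for the Frobenius twist of $X_k$, and $F:X_k\to X'$ for the relative Frobenius morphism. Since $X_k$ is defined over $\bF_p$, the variety $X'$ is a copy of $X_k$ on which $z\in\Gm$ acts as $z^p$. The same notation is used for $\xo$ and $R$.

\begin{lem}\label{l:split}
We have $H^i(X'^\circ,F_*\cO/\cO)=0$ for $i=1,2$.
\end{lem}
\begin{proof}
A splitting of $Y_k^{reg}$ is a section of the $(1-p)$-th power of the canonical bundle. It is therefore the product of $(\omega^n)^{1-p}$ and an element of $R_k$, and so it extends to a splitting of $\xo_k$. Hence $F_*\cO/\cO$ is a direct summand of $F_*\cO$.
\end{proof}

\section{Quantization of the terminalization}\label{s:quant}

\subsection{}\label{ss:graded}
Over $\bC$ or $k$, a {\em graded quantization} of $\xo$ is a $\Gm$-equivariant sheaf $\cD$ of flat, complete algebras over the ring of power series in $\hbar$, with an isomorphism $\cD/\hbar=\cO$ of graded Poisson algebras. Here $\hbar$ has weight $d$. Graded quantizations modulo $\hbar^e$ are defined in the same way. Isomorphisms are required to be graded and to reduce to the identity modulo $\hbar$. We write $\RA(\cD)$ for the direct sum of the weight spaces of $H^0(\xo,\cD)$. Since $H^1(\xo,\cO)=0$, we have $\RA(\cD)/\hbar=R$.

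Locally $\cD/\hbar^2$ is isomorphic to $\cO[\hbar]/\hbar^2$ with the product $fg+\frac{\hbar}{2}\{f,g\}$. The transition maps have the form $1+\hbar\xi$, where $\xi$ is a vector field. Thus $\cD/\hbar^2$ is classified by an element
\[
c(\cD)\in H^1(\xo,\Omega^1).
\]
This class changes sign if we pass to the opposite algebra and replace $\hbar$ by $-\hbar$.

A line bundle $L$ can be given a $\Gm$-linearization. It then deforms to a graded locally free right $\cD$-module $L_\hbar$, because $H^2(\xo,\cO)=0$. The sheaf $\cD^L=\sEnd_\cD(L_\hbar)$ is a graded quantization, obtained by regluing $\cD$ by inner automorphisms. With the appropriate sign convention,
\begin{equation}\label{e:twist}
c(\cD^L)=c(\cD)+c_1(L).
\end{equation}

\begin{thm}[Losev]\label{t:losev}
Every quantization of $R$ has the form $\RA(\cD)/(\hbar-1)$, where $\cD$ is a graded quantization of $\xo$. Moreover, $c(\cD)=\sum_i\lambda_ic_1(L_i)$ for some $\lambda_i\in\bC$ and some line bundles $L_i$ on $X$.
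\end{thm}
\begin{proof}
By \cite[\S3]{Lo1} one can take $\cD=\cD_\lambda$, where $\lambda\in H^2(\xo,\bC)$ is the period. This space is spanned by Chern classes \cite[\S4]{LMM}, and $X$ is $\mathbb Q$-factorial. The $\cD_\lambda$ form an algebraic family in which $\cD_0$ is isomorphic to its opposite and $\cD_\lambda^L=\cD_{\lambda+c_1(L)}$; see \cite[\S\S3, 5]{BPW}. By \eqref{e:twist}, $c(\cD_\lambda)$ is the image of $\lambda$ for all integral $\lambda$, and hence for all $\lambda$.
\end{proof}

\subsection{}
In characteristic $p$ the class $c(\cD)$ still determines $\cD$ to high order.

\begin{prop}\label{p:compare}
Let $2\leq e<p$, and let $\cD_1,\cD_2$ be graded quantizations of $\xo_k$ modulo $\hbar^{e+2}$ with $c(\cD_1)=c(\cD_2)$. Then $\cD_1/\hbar^e\cong\cD_2/\hbar^e$.
\end{prop}
\begin{proof}
Let $2\leq j\leq e$, and let $\phi:\cD_1/\hbar^j\to\cD_2/\hbar^j$ be an isomorphism over a $\Gm$-stable open set. By the Hochschild--Kostant--Rosenberg theorem, the obstruction to lifting $\phi$ locally modulo $\hbar^{j+1}$ is the bivector field $\beta_\phi$ defined by
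\[
\hbar^j\beta_\phi(f,g)\equiv\tilde\phi[f,g]-[\tilde\phi f,\tilde\phi g]\pmod{\hbar^{j+1}},
\]
where $\tilde\phi$ is any local $k[\hbar]$-linear lift. We view $\beta_\phi$ as a $2$-form; its weight is $(2-j)d$. The Jacobi identity modulo $\hbar^{j+2}$ says that it is closed. If we compose $\phi$ with $1+\hbar^{j-1}\xi$, then $\beta_\phi$ changes, up to sign, by the differential of the $1$-form corresponding to $\xi$.

Call $\phi$ {\em good} if $\beta_\phi=0$. A closed form $\beta$ of weight $w$ prime to $p$ is the differential of $\iota_\theta\beta/w$. Therefore, if $j\geq3$, any $\phi$ can be made good without changing it modulo $\hbar^{j-1}$.

We construct good isomorphisms over all of $\xo_k$ by induction on $j$. For $j=2$ an isomorphism exists by hypothesis, and it is good by Lemma \ref{l:forms}. Suppose that $\phi$ is good modulo $\hbar^j$, where $j<e$. On a cover by $\Gm$-stable affine open sets choose lifts $\phi_a$ modulo $\hbar^{j+1}$. By the previous paragraph we may assume that they are good. On overlaps they differ by $1+\hbar^j\xi_{ab}$, where the $\xi_{ab}$ form a cocycle of closed $1$-forms of weight $w=(1-j)d$.

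Now $\xi_{ab}=df_{ab}$ for the cocycle of functions $f_{ab}=\iota_\theta\xi_{ab}/w$. As $H^1(\xo_k,\cO)=0$, we can write $f_{ab}=f_a-f_b$ with $f_a$ of weight $w$. Correct $\phi_a$ by $\hbar^j$ times the Hamiltonian vector field of $f_a$. The corrected isomorphisms are still good, and they glue.
\end{proof}

\subsection{}
Let $A_\hbar$ be the {\em restricted Weyl algebra}. It is the quotient of the Weyl algebra over $k[[\hbar]]$, with generators $x_i,y_i$ ($1\leq i\leq n$) and $[y_i,x_j]=\delta_{ij}\hbar$, by the central elements $x_i^p,y_i^p$. It is free of rank $p^{2n}$, and $A_\hbar[\hbar^{-1}]$ is a matrix algebra. We need the following equivariant form of the canonical quantization of \cite{BK2}.

\begin{prop}\label{p:frob}
There is a graded quantization $\cD_{can}$ of $\xo_k$ with the following structures.
\begin{enumerate}[(1)]
\item A graded central embedding of $\cO_{X'^\circ}[[\hbar]]$ lifting $F^*$, which makes $\cD_{can}$ a twisted form of $A_\hbar$ in the flat topology of $X'^\circ$.
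\item A graded $\cO_{X'^\circ}$-linear anti-involution which sends $\hbar$ to $-\hbar$ and is the identity modulo $\hbar$.
\end{enumerate}
In particular, $c(\cD_{can})=0$.
\end{prop}
\begin{proof}
We recall the local results of \cite{BK2}, which are reviewed in \cite[\S\S1--2]{BV}. Let $G$ be the group scheme of $k[[\hbar]]$-algebra automorphisms of $A_\hbar$. Let $G^{\geq j}$ be the subgroup acting trivially modulo $\hbar^j$, and put $A_0=A_\hbar/\hbar$. Then $G^{\geq1}$ is the group of inner automorphisms, and $G_0=G/G^{\geq1}$ is the automorphism group of the restricted Poisson algebra $A_0$. A primitive of $\omega$ defines a restricted structure on $F_*\cO$. The isomorphisms of $F_*\cO$ with $A_0$ that preserve this structure form a $G_0$-torsor $\mathcal M$ over $X'^\circ$.

We take the primitive $\iota_\theta\omega/d$, and let $\Gm$ act on $x_i,y_i,\hbar$ with weights $0,d,d$. Then $\mathcal M$ is $\Gm$-equivariant.

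The description of $G^{\geq1}$ gives $G^{\geq1}/G^{\geq2}=A_0^\times/\Gm$, and $G^{\geq j}/G^{\geq j+1}=A_0/k$ for $j\geq2$. In the second case $f$ corresponds to conjugation by $1+\hbar^{j-1}f$. Let $\sigma$ be the anti-involution of $A_\hbar$ that fixes $x_i,y_i$ and negates $\hbar$. Conjugation by $\sigma$ is trivial on $G_0$ and acts on $G^{\geq j}/G^{\geq j+1}$ by $(-1)^j$. These commutative groups are killed by the odd prime $p$. Hence the fixed subgroup $G^\sigma$ is obtained from $G_0$ by a tower of extensions, one for each even $j\geq2$, with kernel $A_0/k$.

The obstructions to lifting $\mathcal M$ equivariantly through this tower lie in weight spaces of $H^2(X'^\circ,F_*\cO/\cO)$. They vanish by Lemma \ref{l:split}. The twist of $A_\hbar$ by the resulting $G^\sigma$-torsor has the required structures.
\end{proof}

\subsection{}
We now set $\hbar=1$. Let $L$ be a line bundle on $X_k$, and put $A^L=\RA(\cD_{can}^L)/(\hbar-1)$. This is a finite algebra over $R'$.

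\begin{prop}\label{p:azumaya}
The $R'$-module $A^L$ is Cohen--Macaulay. There is an Azumaya algebra $\cA^L$ of rank $p^{2n}$ on $X'^\circ$ such that:
\begin{enumerate}[(1)]
\item $H^0(\cA^L)=A^L$ and $H^1(\cA^L)=H^2(\cA^L)=0$;
\item the class $b=[\cA^L]\in\Br(X'^\circ)$ does not depend on $L$;
\item $z^*b=-b$ for $z\in k^\times$ with $z^d=-1$.
\end{enumerate}
\end{prop}
\begin{proof}
The graded $R'[\hbar]$-module $\RA(\cD_{can}^L)$ has no $\hbar$-torsion and reduces to $R_k$ modulo $\hbar$. So it is Cohen--Macaulay, and so is $A^L$.

By depth, the first higher direct image of $\cO$ under $\xo_k\subset X_k$ vanishes. Hence the direct image of $\cD_{can}$ is a flat formal deformation of $F_*\cO_{X_k}$ on $X'$. Since $H^2(X_k,\cO)=0$, we may construct $L_\hbar$ and $\cD_{can}^L$ on all of $X'$ as well. The variety $X'\times\bA^1$ is projective over the positively graded ring $R'[\hbar]$. By the graded Grothendieck existence theorem, $\cD_{can}^L$ and $L_\hbar$ are the completions of equivariant coherent sheaves $\widetilde\cA^L$ and $\widetilde L$ on $X'\times\bA^1$, which inherit the algebra and bimodule structures.

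Every point of $X'\times\bA^1$ has a limit in $X'\times\{0\}$ under $\Gm$. Our sheaves are Cohen--Macaulay along $\hbar=0$, and therefore everywhere. In particular they are locally free on $X'^\circ\times\bA^1$.

On this open set the non-Azumaya locus of $\widetilde\cA^L$ is the divisor of the determinant of $\widetilde\cA^L\tens(\widetilde\cA^L)^{op}\to\sEnd(\widetilde\cA^L)$. By Proposition \ref{p:frob}(1), near $X'^\circ\times\{0\}$ it is supported on $\hbar=0$. Any other component would be $\Gm$-stable. Its closure would then meet $X'\times\{0\}$ in a divisor of $X'$, and so it would meet $X'^\circ\times\{0\}$. Thus there is no other component, and the restriction $\cA^L$ of $\widetilde\cA^L$ to $X'^\circ\times\{1\}$ is Azumaya.

The graded Nakayama lemma gives $H^{>0}(X'\times\bA^1,\widetilde\cA^L)=0$. Restricting to $\hbar=1$ and applying \eqref{e:depth} proves (1). The restriction of $\widetilde L$ is an $(\cA^L,\cA^{\cO})$-bimodule of rank $p^{2n}$, which proves (2). Finally, $z$ interchanges the fibers $\hbar=1$ and $\hbar=-1$. By Proposition \ref{p:frob}(2) the restrictions of $\widetilde\cA^{\cO}$ to these fibers are opposite algebras, which proves (3).
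\end{proof}

\section{Simple quotients of enveloping algebras}\label{s:simple}

\subsection{}
This section is independent of the previous two. Let $\fg=\fn^-\oplus\fh\oplus\fn^+$ be a complex semisimple Lie algebra, with Borel subalgebras $\fb^\pm$, and let $U=U(\fg)$. Infinitesimal characters are parametrized by Weyl group orbits in $\fh^*$, so that the trivial module has character $\rho$. For each character $\gamma$ there is a unique maximal ideal $I\subset U$ with this character. We put $A=U/I$ and $\GK A=2m$.

\begin{thm}\label{t:simple}
The following conditions are equivalent:
\begin{enumerate}[(1)]
\item $A$ is smooth;
\item $A$ has finite global dimension;
\item $\langle\gamma,\alpha^\vee\rangle\neq0$ for every root $\alpha$.
\end{enumerate}
\end{thm}

The implication (1)$\Rightarrow$(2) is formal. We prove (3)$\Rightarrow$(1) in \S\ref{ss:regular}, and (2)$\Rightarrow$(3) in \S\S\ref{ss:tor}--\ref{ss:singular}.

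\subsection{}\label{ss:regular}
Assume (3), and let $U_\gamma$ be the central reduction of $U$. Let $\sD$ be a dominant sheaf of twisted differential operators on the flag variety $\cB$ with $H^0(\sD)=U_\gamma$. By \cite{BB1,BB2}, the functor $\sD\tens_{U_\gamma}-$ is an equivalence, and $-\Ltens_{U_\gamma}\sD$ is a derived equivalence on right modules. The same results for $\fg\oplus\fg$ show that $U_\gamma$ is smooth. Consequently
\[
K=A\Ltens_{U_\gamma}U_\gamma\Ltens_{U_\gamma}A
\]
is a perfect complex of $A^e$-modules. It lives in nonpositive degrees, and $H^0(K)=A$. It suffices to show that $K\to A$ splits in $D^b(A^e)$.

The sheaf $\sD^{op}$ is antidominant, so $-\Ltens_{U_\gamma}\sD$ differs from an exact localization functor by the long wall-crossing functor. That functor is a perverse equivalence for the filtrations by $\GK(U/\operatorname{Ann})$; see \cite[\S3]{Lo2}. On the lowest nonzero step of the filtration, which contains the $A$-modules, it is therefore an exact equivalence up to a shift. It follows that, up to a fixed shift, the functor
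\[
V\longmapsto \sD\tens_{U_\gamma}V\Ltens_{U_\gamma}\sD
\]
is exact and faithful on Harish-Chandra $A$-bimodules and preserves simplicity. In particular, $A$ goes to a shift of a simple twisted $D$-module $\mathcal I$ on $\cB\times\cB$. This module is equivariant for the diagonal action of the adjoint group, and hence holonomic.

The complex $K$ goes to a shift of the convolution $\mathcal I*\mathcal I$. This is the direct image of $p_{12}^*\mathcal I\tens p_{23}^*\mathcal I$ under $p_{13}:\cB^3\to\cB^2$. By equivariance, locally over the middle factor this module is the external product of a structure sheaf and two simple modules. So it is simple. The twists cancel along the middle factor, and the other twists can be trivialized locally on the target. Hence the relative hard Lefschetz theorem for semisimple holonomic $D$-modules \cite{Mo} applies to $p_{13}$.

Take an ample class on the middle factor,
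\[
\kappa\in H^2(\cB,\bC)=\Ext^2_{\sD\boxtimes\sD^{op}}(\sD,\sD)=\Ext^2_{U_\gamma^e}(U_\gamma,U_\gamma).
\]
The Lefschetz operator is induced by the action of $\kappa$ on the middle tensor factor of $K$. It is therefore a morphism $K\to K[2]$ in $D^b(A^e)$, and not only in $D^b(U_\gamma^e)$. By hard Lefschetz there is an integer $\ell$ such that the maps $\kappa^i:H^{-\ell-i}(K)\to H^{-\ell+i}(K)$ are isomorphisms for all $i\geq0$. Thus $H^{-2\ell}(K)$ is the lowest cohomology of $K$, and the composition
\[
H^{-2\ell}(K)\longrightarrow K[-2\ell]\xrightarrow{\ \kappa^\ell\ }K\longrightarrow A
\]
is an isomorphism. This is the required splitting.

\subsection{}\label{ss:tor}
Now let $\gamma$ be arbitrary. Let $\cC^\pm$ be the category of finitely generated left $A$-modules on which $\fb^\pm$ acts locally finitely. Define $\cC^-_{r}$ in the same way, using right modules and $\fb^-$.

We use the following classical facts; see \cite{Ja}. A nonzero finitely generated module with character $\gamma$ has $\GK\geq m$, with equality in the three categories just defined. A nonzero Harish-Chandra bimodule with character $\gamma$ has $\GK\geq2m$. For a finitely generated $U$-module $V$, the module $\Ext^j_U(V,U)$ vanishes for $j<\dim\fg-\GK V$, and it has $\GK\leq\dim\fg-j$. It follows that
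\begin{equation}\label{e:cm}
\Ext^j_U(V,U)=0\quad\text{for } j\neq\dim\fg-\GK V,
\end{equation}
both for $V$ in any of the three categories and for $V=A$.

\begin{lem}\label{l:depth}
If $M\in\cC^-$ and $N\in\cC^+$, then $\Ext^i_A(M,N)=0$ for $i<m$.
\end{lem}
\begin{proof}
The module $N$ is finitely generated over $U^-=U(\fn^-)$. Compute $\RHom_U(N,U)$ by means of the relative Koszul resolution with terms $U\tens_{U^-}(\bigwedge^i(\fg/\fn^-)\tens N)$, and filter by the degree in $\fg/\fn^-$. The associated graded complex is the tensor product of $\RHom_{U^-}(N,U^-)$ with the Koszul complex $S(\fg/\fn^-)\tens\bigwedge(\fg/\fn^-)^*$. Hence
\[
\Ext_U^{j+\dim\fb^+}(N,U)\cong\Ext^j_{U^-}(N,U^-).
\]
By \eqref{e:cm}, $N$ has projective dimension at most $\dim\fn^--m$ over $U^-$. Poincar\'e duality now gives $H^i(\fn^-,N)=0$ for $i<m$. Since $M$ has a resolution by modules induced from finite dimensional $\fb^-$-modules, we get $\Ext^i_U(M,N)=0$ for $i<m$.

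Finally, consider the spectral sequence
\[
\Ext^i_A(\Tor_j^U(A,M),N)\Longrightarrow\Ext_U^{i+j}(M,N).
\]
The modules $\Tor_j^U(A,M)$ lie in $\cC^-$. Let $i$ be minimal such that $\Ext^i_A(M,N)\neq0$ for some $M\in\cC^-$. This group survives in the spectral sequence, so $i\geq m$.
\end{proof}

\begin{lem}\label{l:tor}
Suppose that $A$ has finite global dimension. Then $\Tor_j^A(M',N)=0$ for all $j>0$, $M'\in\cC^-_r$ and $N\in\cC^+$.
\end{lem}
\begin{proof}
Regard $A$ as a right $U$-module, and let $Q=\Ext_U^{\dim\fg-2m}(A,U)$. This Harish-Chandra bimodule is a finitely generated right $A$-module with $\GK Q=2m$. So it is not a torsion module, and $\Hom_A(Q,A)\neq0$. Since $A$ is simple, $A$ is a direct summand of a finite sum of copies of $Q$.

By \eqref{e:cm} we have $\Ext^j_A(M',Q)=\Ext_U^{j+\dim\fg-2m}(M',U)=0$ for $j\neq m$. Hence $\RHom_A(M',A)=M[-m]$ for a finitely generated left module $M$. It lies in $\cC^-$, because $\fb^-$ acts locally finitely on $M'$ and $\operatorname{ad}\fb^-$ acts locally finitely on $A$. As $M'$ is perfect, $\Tor_j^A(M',N)=\Ext_A^{m-j}(M,N)$. Lemma \ref{l:depth} completes the proof.
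\end{proof}

\subsection{}\label{ss:singular}
Suppose that (3) fails. We can choose a dominant representative $\gamma\in\fh^*$ and a simple root $\alpha$ with $\langle\gamma,\alpha^\vee\rangle=0$. Then $I$ is the annihilator of the simple module $L$ of highest weight $\gamma-\rho$. Let $\Delta$ be the Verma module over $\bC[\epsilon]/\epsilon^2$ generated by a vector $v$ of weight $\gamma-\rho+\epsilon\alpha$.

We claim that every $u\in I$ of weight zero kills $v$. Let $\fl$ be the Levi subalgebra with roots $\pm\alpha$. On vectors killed by the nilradical of $\fl+\fb^+$, the element $u$ acts through its Harish-Chandra projection
\[
u_\fl\in U(\fl)^\fh=Z(\fl)[\alpha^\vee].
\]
The highest vector of $L$ has $\alpha^\vee$-weight $-1$, so it generates an infinite dimensional $\fl$-module. As $u_\fl$ kills this module, all its coefficients in $Z(\fl)$ vanish at $\gamma$. These coefficients are $s_\alpha$-invariant polynomials on $\fh^*$, and $s_\alpha\gamma=\gamma$. So they also vanish at $\gamma+\epsilon\alpha$, which proves the claim.

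It follows that $\epsilon v\neq0$ in $N=\Delta/I\Delta\in\cC^+$. Let $N_1=\epsilon N$, which is a highest weight module, and let $M'\in\cC^-_r$ be its restricted dual. Let $v^*\in M'$ be the weight vector with $v^*(\epsilon v)=1$. The evaluation pairing shows that $v^*\tens\epsilon v\neq0$ in $M'\tens_AN_1$. On the other hand, in $M'\tens_AN$ we have
\[
2\,v^*\tens\epsilon v=v^*\tens(\alpha^\vee+1)v=v^*(\alpha^\vee+1)\tens v=0.
\]
Therefore $\Tor_1^A(M',N/N_1)\neq0$. By Lemma \ref{l:tor}, $A$ has infinite global dimension. This finishes the proof of Theorem \ref{t:simple}.

\section{Noncommutative crepant resolutions}\label{s:nccr}

\subsection{}
We return to the notation of \S\ref{ss:setup}.

\begin{defin}[\cite{VdB1}]
A {\em noncommutative crepant resolution} of a normal Gorenstein domain $R$ is an algebra $\End_R(M)$, with $M$ a nonzero finitely generated reflexive module, which is Cohen--Macaulay over $R$ and has finite global dimension.
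\end{defin}

The following is our main result; it is proved in Section \ref{s:proof}.

\begin{thm}\label{t:main}
Let $Y=\Spec R$ be a conical symplectic singularity. If $R$ has a smooth quantization, then $R$ has a noncommutative crepant resolution $\End_R(M)$ with $M$ graded.
\end{thm}

The hypothesis holds when $Y$ has a symplectic resolution, by the localization theorem of \cite{BPW}. It also holds for a quotient of a symplectic vector space by a finite group, since the invariants in the Weyl algebra are Morita equivalent to the crossed product. We now give examples of neither kind.

\subsection{}
Let $\Orb$ be a nilpotent orbit in a semisimple Lie algebra $\fg$. Then $\Spec\bC[\Orb]$ is the normalization of $\overline\Orb$, and it is a conical symplectic singularity. We recall some results of \cite{Lo1,LMM,MM}.

The orbit is {\em birationally rigid} if $\Spec\bC[\Orb]$ is $\mathbb Q$-factorial and terminal. In this case $\bC[\Orb]$ has a unique quantization. The kernel of the comoment map from $U(\fg)$ to this quantization is a maximal ideal. Its infinitesimal character $\gamma(\Orb)$ is computed in all cases in \cite{LMM,MM}.

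An arbitrary orbit $\Orb$ is birationally induced from a birationally rigid orbit $\Orb_\fl$ in a Levi subalgebra $\fl$, and this pair is unique up to conjugacy. For each $\lambda\in(\fl/[\fl,\fl])^*$ there is a quantization $A_\lambda$ of $\bC[\Orb]$ with infinitesimal character $\gamma(\Orb_\fl)+\lambda$. A symplectic resolution exists precisely when $\Orb_\fl=0$.

\begin{cor}\label{c:orbits}
\begin{enumerate}[(1)]
\item If $\gamma(\Orb_\fl)$ is regular for $\fl$, then $\bC[\Orb]$ has a noncommutative crepant resolution.
\item If $\Orb$ is birationally rigid, then the quantization of $\bC[\Orb]$ has finite global dimension if and only if $\gamma(\Orb)$ is regular.
\end{enumerate}
\end{cor}
\begin{proof}
Take $\lambda$ very general, and let $\gamma=\gamma(\Orb_\fl)+\lambda$. Every root that is integral for $\gamma$ is then a root of $\fl$. In particular, $\gamma$ is regular if and only if $\gamma(\Orb_\fl)$ is regular for $\fl$.

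The codimension in the nilpotent cone of the associated variety of a maximal ideal depends only on the integral root system and its singular subsystem \cite[\S3]{LMM}. Induction of orbits preserves codimension. Hence the maximal ideal $I$ with character $\gamma$ satisfies $\GK(U/I)=\dim\Orb$. The kernel of $U\to A_\lambda$ is a prime ideal contained in $I$, and its quotient has the same dimension. So the kernel equals $I$.

The Harish-Chandra bimodule $A_\lambda$ has multiplicity one along $\Orb$. Thus $A_\lambda/(U/I)$ has $\GK<\dim\Orb$, and it vanishes by \S\ref{ss:tor}. We conclude that $A_\lambda=U/I$. Both assertions now follow from Theorems \ref{t:simple} and \ref{t:main}.
\end{proof}

\subsection{}
For example, the rigid orbits $4A_1$, $2A_2+2A_1$, $2A_3$ and $A_4+A_3$ in $E_8$ have dimensions $128$, $168$, $188$ and $200$. Their characters are $\rho/2$, $\rho/3$, $\rho/4$ and $\rho/5$ \cite{MM}. Hence their normalized closures have noncommutative crepant resolutions. These orbits are simply connected, so the singularities are not quotient singularities.

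For the minimal orbit outside type $A$, the maximal ideal is the Joseph ideal. By the table in \cite{Jo}, its character is regular in types $B$, $C$, $F_4$, $G_2$ and singular in types $D$ and $E$.

\section{Proof of the main theorem}\label{s:proof}

\subsection{}
We first establish two auxiliary results, one on Brauer groups and one on lifting to characteristic $0$. They are combined with Section \ref{s:quant} in \S\ref{ss:end}. We use the notation of \S\ref{ss:reduction}, and put
\[
S=\xo_k\times_{Y_k}\Spec\wh R_k.
\]
This is a regular integral scheme. The map $S\to\Spec\wh R_k$ is an isomorphism over $Y_k^{reg}$. As in \S\ref{ss:term}, the groups $H^0$ and $H^1$ of a vector bundle on $S$ are finite $\wh R_k$-modules.

\subsection{}
The use of the Cartier operator together with a contracting action in the next proof is in the spirit of \cite{KT}.

\begin{lem}\label{l:brauer}
Let $z\in k^\times$. If $b\in\Br(S)$ has order a power of $p$ and $z^*b=-b$, then $b=0$.
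\end{lem}
\begin{proof}
If $b\neq0$, then some multiple of $b$ has order $p$. As $p$ is odd, it suffices to show that $z$ acts trivially on $\Br(S)[p]$. This group is a quotient of $H^1_{et}(S,\cO^\times/\cO^{\times p})$. Consider the exact sequence of \'etale sheaves
\[
0\longrightarrow\cO^\times/\cO^{\times p}\longrightarrow\Omega^1_{cl}\xrightarrow{\ 1-C\ }\Omega^1\longrightarrow0,
\]
where $C$ is the Cartier operator. The order of $z$ is finite and prime to $p$. So it is enough to show that $z$ acts trivially on the cokernel of $1-C$ in degree $0$ and on its kernel in degree $1$.

By flat base change, the groups $H^0$ and $H^1$ of $\Omega^1_{cl}$ and $\Omega^1$ on $S$ are the products of the weight spaces of the same groups on $\xo_k$. The weights are bounded below. The operator $C$ divides weights by $p$, and it kills the weights prime to $p$. Its kernel is the sheaf $F_*\cO/\cO$. By Lemma \ref{l:split}, $C$ is surjective on $H^0$ and injective on $H^1$.

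Let $\eta_0$ be a global $1$-form of weight $w\neq0$. Choose closed forms $\eta_i$ of weight $p^iw$ with $C\eta_i=\eta_{i-1}$ for $i\geq1$. If $w<0$, this forces $\eta_0=0$. If $w>0$, then $\eta_0=(C-1)\sum_{i\geq1}\eta_i$, and these expressions may be summed over all $w>0$. So the cokernel is a quotient of the weight zero subspace.

Now let $x=(x_w)\in H^1(S,\Omega^1_{cl})$ be killed by $1-C$. Injectivity of $C$ gives $x_w=0$ for $p\nmid w$. If $x_w=0$, then $Cx_{pw}=0$, and hence $x_{pw}=0$. By induction $x$ has weight zero.
\end{proof}

\subsection{}
The next result replaces the usual lifting of tilting bundles. The last step of its proof is the argument for gradability of rigid modules from \cite{KMV}.

\begin{prop}\label{p:lift}
Let $E$ be a vector bundle of rank $r>0$ on $S$ with $H^1(\sEnd\,E)=H^2(\sEnd\,E)=0$. Suppose that $\End(E)$ is Cohen--Macaulay over $\wh R_k$ and has finite global dimension. Then the conclusion of Theorem \ref{t:main} holds for $R$.
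\end{prop}
\begin{proof}
{\em Step 1.} Put $T=\wh R_W$. This is a complete local normal domain of dimension $2n+1$. Let $S_j=\xo_W\times_{Y_W}\Spec(T/p^j)$. Since $H^2(\sEnd\,E)=0$, the bundle $E=E_1$ lifts to a compatible system of bundles $E_j$ on $S_j$. Since $H^1(\sEnd\,E)=0$, the maps $\End(E_{j+1})\to\End(E_j)$ are surjective. Thus $B=\varprojlim\End(E_j)$ is a finite $T$-algebra without $p$-torsion, and $B/pB=\End(E)$. It follows that $B$ is Cohen--Macaulay, has rank $r^2$, and has finite global dimension.

\smallbreak
{\em Step 2.} We show that the $B$-module $N=\varprojlim H^0(E_j)$ is finite of rank $r$ over $T$. Consider the exact sequences
\[
0\longrightarrow E\xrightarrow{\ p^j\ }E_{j+1}\longrightarrow E_j\longrightarrow0
\]
and their boundary maps $\partial_j:H^0(E_j)\to H^1(E)$. For the map $p:E_j\to E_{j+1}$ we have $\partial_{j+1}\circ p=\partial_j$. So the images of the $\partial_j$ increase, and they stabilize at some index $j_0$ because $H^1(E)$ is Noetherian.

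Therefore, for $j>j_0$, any section of $E_j$ lifts to $E_{j+1}$ after it is corrected by an element of $p^{j-j_0}H^0(E_{j_0})$. The successive corrections converge. Hence $N/pN$ is identified with the image of $H^0(E_{j_0+1})$ in $H^0(E)$. The cokernel of this map embeds in $H^1(E_{j_0})$, which is supported over the singular locus of $Y_k$. So $N/pN$ is finite of rank $r$ over $\wh R_k$. As $N$ is $p$-adically complete and has no $p$-torsion, the claim follows.

\smallbreak
{\em Step 3.} The algebra $B$ is Azumaya at the points of the special fiber that lie over $Y_k^{reg}$. Its non-Azumaya locus is closed, and meets the special fiber in dimension at most $2n-2$. Since $T$ is local, this locus has codimension at least $2$ in $\Spec T$. Let $M_W$ be the double dual of $N$ over $T$. By comparing ranks we see that $B\to\End_T(M_W)$ is an isomorphism in codimension one. Both sides are reflexive, so it is an isomorphism.

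\smallbreak
{\em Step 4.} The map $T\to\wh R$ induced by $W\subset\bC$ is flat. Indeed, it is obtained by localizing at the ideal of elements of positive degree, completing, and extending the coefficient field from $W[1/p]$ to $\bC$. Each of these operations preserves the Cohen--Macaulay property and finiteness of global dimension. For the last one, note that the quotient by the radical stays semisimple under a field extension in characteristic $0$. Thus $\wh M=M_W\tens_T\wh R$ defines a noncommutative crepant resolution of $\wh R$.

\smallbreak
{\em Step 5.} The obstruction to lifting the Euler field $\theta$ to a connection operator on $E_j$ lies in $H^1(\sEnd\,E_j)=0$. By the surjectivity in Step 1, the lifts can be chosen compatibly. We obtain an operator $\nabla$ with $\nabla(fs)=\theta(f)s+f\nabla(s)$ on $N$, hence on $M_W$ and on $\wh M$.

Filter $\wh M$ by the submodules $\wh R_{\geq i}\wh M$. The $i$-th graded piece is finite dimensional, and the eigenvalues of $\nabla$ on it lie in $\Sigma+i$ for a fixed finite set $\Sigma\subset\bC$. So $\wh M$ is the product of the generalized eigenspaces of $\nabla$. Their direct sum $M$ is a finitely generated $\bC$-graded $R$-module with completion $\wh M$. Decomposing it according to the classes of the degrees modulo $\bZ$ and shifting, we make it $\bZ$-graded.

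For finitely generated graded modules and finite graded algebras over $R$, reflexivity, the Cohen--Macaulay property and finiteness of global dimension can be checked after completing at the vertex. So $\End_R(M)$ is a noncommutative crepant resolution.
\end{proof}

\subsection{}\label{ss:end}
We now prove Theorem \ref{t:main}. Let $A$ be a smooth quantization of $R$. By Theorem \ref{t:losev} we have $A=\RA/(\hbar-1)$, where $\RA=\RA(\cD)$ and $c(\cD)=\sum\lambda_ic_1(L_i)$. The graded algebra $\RA$ is finitely presented. Choose $e\geq2$ so that it has generators and relations in degrees less than $ed$.

We enlarge the ring $\Lambda$ of \S\ref{ss:reduction} so that it contains $1/e!$ and the numbers $\lambda_i$. We also require that the bundles $L_i$, the quantization $\cD/\hbar^{e+2}$, the formula for $c(\cD)$, the presentation of $\RA$, and the map $\RA\to H^0(\cD/\hbar^{e})$ be defined over $\Lambda$. After localizing $\Lambda$, the algebra $\RA_\Lambda$ is flat over $\Lambda[\hbar]$ and $\RA_\Lambda/\hbar=R_\Lambda$.

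We further require that a finite resolution of $A$ by finitely generated projective bimodules be defined over $\Lambda$. The homology of the resulting augmented complex is finitely generated over the Noetherian ring $A_\Lambda^e$, and it vanishes over $\bC$. So it is killed by one more localization of $\Lambda$. All terms of this complex are flat over $\Lambda$, and hence it stays exact under any base change.

Only now do we choose the homomorphism \eqref{e:point}. By the last paragraph, $A_k$ has finite global dimension.

\subsection{}
Let $m_i\in\bZ$ represent the image of $\lambda_i$ in $\bF_p$. This is the place where we need the residue field to be prime. Put $L=\bigotimes L_i^{\tens m_i}$. By \eqref{e:twist} and Proposition \ref{p:frob}, the quantization $\cD_{can}^L$ and the reduction of $\cD/\hbar^{e+2}$ have the same class $c$. Proposition \ref{p:compare} then gives an isomorphism
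\[
\RA_k/\hbar^e\cong\RA(\cD^L_{can})/\hbar^e.
\]
Reduction modulo $\hbar^e$ does not affect the degrees below $ed$. By our choice of $e$, this isomorphism lifts to a graded homomorphism $\RA_k\to\RA(\cD^L_{can})$. It is the identity modulo $\hbar$, so it is an isomorphism. Therefore $A^L\cong A_k$ has finite global dimension.

Identify $X'$ with $X_k$ and $R'$ with $R_k$, and pull back the Azumaya algebra $\cA^L$ to $S$. Its Brauer class is killed by $p^n$. By Proposition \ref{p:azumaya}, this class is sent to its negative by an element of $k^\times$. Lemma \ref{l:brauer} shows that the pullback has the form $\sEnd\,E$ for a vector bundle $E$ on $S$.

By Proposition \ref{p:azumaya} and flat base change, we have $H^1(\sEnd\,E)=H^2(\sEnd\,E)=0$, and $\End(E)=A^L\tens_{R_k}\wh R_k$ is Cohen--Macaulay. Being a central completion of $A^L$, this algebra has finite global dimension. Proposition \ref{p:lift} now applies, and Theorem \ref{t:main} follows.

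\end{document}
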